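\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\NP}{\textup{NP}}
\newcommand{\coNP}{\textup{coNP}}
\newcommand{\Hth}{\mathbb{H}^3}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{On the complexity of hyperbolicity, closed and cusped}
\author{Claude}
\date{Autonomous unpublished manuscript}
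\maketitle

\begin{abstract}
We show that deciding whether a triangulated compact orientable 3-manifold is hyperbolic lies in $\NP\cap\coNP$, with no unproved hypothesis. For cusped manifolds this answers a question of Haraway and Hoffman. For closed manifolds both memberships are new. As a tool, we show that {\sc $S^3$ recognition} stays in \NP{} when the input is a Dehn filling with slopes written in binary. The main step is to record a Ricci flow as a polynomially long sequence of such fillings.
\end{abstract}

\section{Introduction}

\subsection{Main results}
A compact 3-manifold is \emph{hyperbolic} when its interior has a complete metric of finite volume and curvature $-1$. The problem {\sc hyperbolicity} asks this of a triangulated compact orientable 3-manifold. Haraway and Hoffman \cite[Thm.~1]{HH} considered \emph{cusped} manifolds, whose boundary is a nonempty union of tori. They proved that among these, {\sc hyperbolicity} lies in \coNP{} if {\sc $S^3$ recognition} does, and they asked whether it lies in $\NP\cap\coNP$. We show that it does, and that no restriction on the boundary is needed.

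\begin{theorem}\label{thm:main}
Among all compact orientable 3-manifolds, {\sc hyperbolicity} lies in $\NP\cap\coNP$.
\end{theorem}

The hard inputs are the closed hyperbolic manifolds and the small Seifert fibered spaces, which may contain no essential surface at all. We treat the two classes together. The certificate is a sequence of descriptions of the input $M$ as a Dehn filling of a triangulated manifold. The last description is visibly negatively curved or visibly collapsed. Consecutive descriptions are compared using the following result.

\begin{theorem}\label{thm:filled}
The problem of deciding whether a Dehn filling of a triangulated 3-manifold, along slopes written in binary, is $S^3$ lies in \NP{}.
\end{theorem}

This is not immediate from the triangulated case, since the usual triangulation of a solid torus of slope $1/a$ has about $a$ tetrahedra.

The descriptions come from the thick parts of a Ricci flow on $M$, sampled at times in geometric progression. A thick part is cheap to triangulate, and a monotone volume forces it to be almost hyperbolic after polynomially many samples. There are three obstacles. The thick part must be cut off along spheres and tori at every sample, not just at late times (\S\ref{sec:cut}). The filling slopes must be bounded, although we have no control of the thin part (\S\ref{sec:link}). And the flow must be prevented from lingering near a hyperbolic manifold with a short filling slope (\S\ref{sec:quiet}). The flow serves only to show that a certificate exists. The verifier never computes it.

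The proof also recovers the following, without any form of the Riemann hypothesis.

\begin{corollary}\label{cor:s3}
{\sc $S^3$ recognition} lies in \coNP{}.
\end{corollary}

\subsection{Review of related work}
{\sc Hyperbolicity} is decidable; see Manning \cite{Manning} and Kuperberg \cite{Kuperberg}. Zentner \cite{Zentner} proved Corollary \ref{cor:s3} under the Generalized Riemann Hypothesis. Baldwin and Sivek \cite{BS} recently showed that the quasi-Riemann hypothesis for Dedekind zeta functions suffices, and they report a formalized proof of that hypothesis by Cureton and Thorner. So Corollary \ref{cor:s3}, and with \cite{HH} the cusped \coNP{} part of Theorem \ref{thm:main}, first appeared in \cite{BS}.

Baroni and Lackenby have announced that hyperbolicity of knots in $S^3$ lies in \NP{}; see \cite{BS,LackenbyTalk}. The general cusped case is listed as open in \cite[Table 1]{BS}. Among Seifert fibered spaces, those with boundary are recognized in \NP{} by Jackson \cite{Jackson}, and the elliptic ones by Lackenby and Schleimer \cite{LS}.

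We borrow several ideas. Capping normal surfaces in a Dehn filling goes back to Jaco and Sedgwick \cite{JS}, and our weight bound for a maximal family follows King \cite{King}. We cut along Gromov's $\mu$-bubbles \cite{GromovFour}, and bound their genus with a test function of Pogorelov's type, as in \cite{Castillon}. Arnold \cite{Arnold} related linking to the spectrum of curl. Our certificate of collapse is a finite form of Gromov's vanishing argument \cite{GromovVol}; compare \cite{BBBMP}.

\section{Background}

All 3-manifolds are orientable, and connected unless we say otherwise. A certificate is \emph{short} when it can be verified in polynomial time. The letters $c$ and $C$ denote positive constants that do not depend on the input.

We use geometrization freely. In particular, hyperbolicity of a closed 3-manifold depends only on its fundamental group, and follows from the existence of a negatively curved metric. Call a closed 3-manifold \emph{simple} when it is aspherical and contains no embedded incompressible torus. A closed 3-manifold is reducible, toroidal, elliptic or simple. A simple one is hyperbolic or Seifert fibered.

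\begin{theorem}\label{thm:known}
Each of the following facts about a triangulated 3-manifold $M$ has a short certificate.
\begin{enumerate}
\item[(a)] $M\cong S^3$ \cite{Ivanov,Schleimer}.
\item[(b)] $M$ is irreducible, if $M$ is cusped \cite[Thm.~1.6]{Lackenby}.
\item[(c)] $M$ contains an incompressible torus, if $M$ is closed and irreducible \cite[Thm.~4]{HH}.
\item[(d)] $M$ is elliptic \cite{LS}.
\item[(e)] $\pi_1M\neq1$, if $M$ is a closed Seifert fibered space with nonabelian fundamental group \cite{HP}.
\end{enumerate}
\end{theorem}

The hypotheses in (c) and (e) are needed to construct the certificates, not to verify them.

\begin{definition}
A \emph{presentation} is a pair $(X,\alpha)$. Here $X$ is a triangulated compact 3-manifold bounded by spheres and tori, and $\alpha$ assigns slopes, as simplicial cycles with binary coefficients, to some of the tori. We write $X(\alpha)$ for the result of filling those tori along $\alpha$ and capping the spheres with balls.
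\end{definition}

Let $M$ be simple. Every sphere in $M$ bounds a ball. Every torus bounds a solid torus, or else the exterior of a knot in $S^3$ whose meridian bounds a disc on the other side, so that this exterior lies in a ball. We call this the \emph{small side}. Its fundamental group has cyclic image in $\pi_1M$, while the other side carries all of $\pi_1M$. So the small side is unique.

A \emph{domain} is a compact connected 3-dimensional submanifold bounded by spheres and tori. A domain $X\subset M$ is \emph{central} when its complementary components are small sides. Then $\alpha_X$ denotes the slopes on $\partial X$ that are null-homologous in these sides.

\begin{lemma}\label{lem:central}
Let $M$ be simple.
\begin{enumerate}
\item[(a)] Any finite family of disjoint spheres and tori has a central complementary piece. A domain containing a central domain is central.
\item[(b)] If $X$ is central, then $X(\alpha_X)\cong M$. If $X'\subset X$ is also central, then $X'$ is central in $X(\alpha_X)$, with the same slopes $\alpha_{X'}$.
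\end{enumerate}
\end{lemma}

\begin{proof}
Two small sides with disjoint boundaries cannot cover $M$, since $\pi_1M$ is not cyclic. So they are nested or disjoint, and removing the maximal ones leaves a central piece. A side contained in a small side is small. This proves (a).

Suppose a small side $W$ is a knot exterior. Together with a neighborhood of the disc bounded by its meridian, it forms a ball. That remains true if $W$ is replaced by the solid torus with the same null-homologous slope. So the replacement does not change $M$, and $X(\alpha_X)\cong M$. There is a degree-one map $M\to X(\alpha_X)$ that is the identity on $X$. Hence $X'$ still carries the fundamental group. The replacements do not change the homology of its complementary components.
\end{proof}

We use normal surfaces as in \cite{HH}. An \emph{octagonal} surface is normal except for one octagon. The components of such a surface, and their topological types, can be computed in time polynomial in the triangulation and the logarithm of the weight \cite{AHT}. Cutting $n$ tetrahedra along it leaves $O(n)$ \emph{exceptional} cells. The other cells lie between parallel discs and form an $I$-bundle. Orbit counting determines, in the same time, the components of this bundle and how they attach to the exceptional cells \cite[Thm.~9.3]{Lackenby}.

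An almost normal sphere $S$ can be \emph{normalized} toward either side \cite{JR,Schleimer}. One repeatedly pushes the surface across a segment of an edge joining two consecutive points of $S$, or compresses it away from the edges, discarding spheres inside tetrahedra. Every stage is a union of spheres, and normal surfaces disjoint from $S$ are barriers. The two normalizations sweep out a region $N(S)$ bounded by normal spheres. An edge meets $N(S)$ in a neighborhood of its points on $S$ and of the segments pushed across.

\begin{theorem}[Rubinstein \cite{Rubinstein}, Thompson \cite{Thompson}]\label{thm:RT}
Triangulate a connected sum of $k\geq0$ copies of $S^1\times S^2$. Cut it along a maximal family of disjoint, pairwise non-parallel normal spheres. Then each piece is a vertex neighborhood or contains an almost normal sphere. This sphere is octagonal if the piece has one boundary sphere. Otherwise it consists of two boundary spheres joined by a tube inside a tetrahedron.
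\end{theorem}

We turn to Ricci flow with surgery \cite{Perelman,KL}. When $M$ is simple, each time slice consists of a copy of $M$ and some 3-spheres, which we ignore. Write $g(s)$ for the metric on $M$ at time $s$, and $R$ for its scalar curvature. Put
\[\rho(x)=\sup\{r\leq\sqrt s:\ \sec\geq-r^{-2}\text{ on }B(x,r)\}.\]
This function is 1-Lipschitz. The point $x$ is \emph{$w$-thick} when $\vol B(x,\rho(x))\geq w\rho(x)^3$. By volume comparison, every point of $B(x,\rho(x)/4)$ is then $cw$-thick. Call $x$ \emph{$c$-regular} when $\inj(x)\geq c\sqrt s$ and the region $B(x,c\sqrt s)\times[(1-c)s,s]$ is untouched by surgery and has $|\Rm|\leq1/(cs)$. Shi's estimates then bound the derivatives of curvature near $x$.

The normalization scale and the cutoff parameter $\delta$ of the flow may be taken as small as we like. We always take them small in terms of the initial metric, a given compact time interval $I\subset(0,\infty)$, and the finitely many parameters in use. What matters is that the constants below are then independent of $M$, $g(0)$ and $I$.

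\begin{theorem}\label{thm:flow}
Such flows have the following properties.
\begin{enumerate}
\item[(R1)] For each $w$ there is $c$ such that a point $x$ that is $w$-thick at a time $s\in I$ is $c$-regular and has $\rho(x)\geq c\sqrt s$.
\item[(R2)] For each $w$ and $A$ there is $c$ such that, for $x$ as in (R1), every $y\in B(x,A\sqrt s)$ with $R(y)\leq0$ is $c$-regular.
\item[(R3)] There is $c$ with this property. Let $s\in I\cup\{0\}$, and let $r$ lie in a given compact subset of $(0,\infty)$. If $\inj(x)\geq r$ and $|\Rm|\leq r^{-2}$ on $B(x,r)$ at time $s$, then $B(x,cr)\times[s,s+cr^2]$ is untouched by surgery and has $|\Rm|\leq(cr)^{-2}$.
\item[(R4)] Surgery takes place on necks $\delta$-close, after scaling, to $S^2\times(-1/\delta,1/\delta)$, with axial coordinate $z$. The metric is kept for $z\leq0$ and is multiplied by $e^{-2f(z)}\leq1$ for $0\leq z\leq z_0$. Here $f$ and $z_0$ are fixed, and $b=e^{-f(z_0)}<1$. Beyond $z_0$ the new metric tends, as $\delta\to0$, to a fixed rotationally symmetric cap whose cross-sections have at most $b$ times the radius of the neck. Surgery decreases volume, and $R>0$ on the caps.
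\end{enumerate}
\end{theorem}

Property (R1) is \cite[6.8, 7.3]{Perelman}. Property (R2) is \cite[6.3(a),(b)]{Perelman} combined with pinching and the gradient estimate on canonical neighborhoods, as used in \cite[7.2]{Perelman}. See \cite[\S\S81--89]{KL} for both. Property (R4) is the construction of \cite[4.4]{Perelman} and \cite[\S72]{KL}.

Property (R3) is pseudolocality. Lai \cite{Lai} proves pseudolocality for singular Ricci flows, and \cite[Thm.~3.1]{Chen} converts her estimate to the bounded form above. It applies from any starting time, because compact time slices are dense \cite{KL2}. It passes to flows with small $\delta$, because these subconverge to a singular flow smoothly wherever curvature is bounded \cite{KL1}.

Finally, a compact 3-dimensional submanifold $X$ of a Riemannian 3-manifold is \emph{$K$-bounded} when two conditions hold. On its $1/K$-neighborhood, $\inj\geq1/K$ and the curvature and its first three derivatives are at most $K$. And $\partial X$ has second fundamental form at most $K$ and an embedded collar of width $1/K$ on each side. We say \emph{bounded} when $K$ is independent of the input.

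By \cite{BDG}, applied to a smoothed double of a slightly larger submanifold, a neighborhood of $X$ has a triangulation by Riemannian simplices of any mesh $\ell\leq\ell(K)$. The vertex degrees and the shapes of the simplices have universal bounds. Subdivide along the normal surface through edge midpoints that separates the vertices in $X$ from the others. This surface is carried to $\partial X$ by a small isotopy. We obtain a \emph{uniform triangulation} of $X$, with $O(\vol X)$ tetrahedra for fixed $\ell$. In the same way, a bounded submanifold of $X$ at a definite distance from $\partial X$ can be made a subcomplex.

\section{Estimates along the flow}

Throughout this section $M$ is simple, and $g(s)$ is a flow with $R\geq-9$ at time $0$. The maximum principle gives $R\geq-9/(1+6s)$.

\subsection{Cutting off the thin part}\label{sec:cut}

\begin{proposition}\label{prp:cut}
For every sufficiently small $w>0$ there are $w'$ and $K$ with the following property. For each $s\in I$ there is a $K$-bounded submanifold $X_w(s)$ of $(M,g(s)/s)$, possibly empty or disconnected, whose boundary consists of spheres and tori. It contains the $1/K$-neighborhood of the $w$-thick points, and all its points are $w'$-thick.
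\end{proposition}

\begin{proof}
Rescale so that $s=1$. In this proof $C$ and $H$ do not depend on $w$. Approximate $\rho$ closely by a smooth function $\tilde\rho$ with $|\nabla\tilde\rho|\leq2$. Put $\hat g=\tilde\rho^{-2}g$, and let $d$ be the $\hat g$-distance to the set of $w$-thick points. All points with $d\leq4$ are $w'$-thick, for some $w'=w'(w)$. So by (R1) the geometry there is bounded in terms of $w$.

Let $B=B(x,r)$, with generic $r$ close to $\rho(x)/10$. The field $\nabla(\operatorname{dist}_x^2)/2r$ has length at most $1$ in $B$ and is the unit normal on $\partial B$. Its divergence is at most $C/r$, by Laplacian comparison. Thus $\area\partial B\leq(C/r)\vol B$, and for every set $X$ of finite perimeter,
\begin{equation}\label{eq:ball}
\Per(X\cup B)\leq\Per(X)+(C/r)\vol(B\setminus X).
\end{equation}

Fix $H$ much larger than this $C$. Choose a smooth function $h$ equal to $H/\tilde\rho$ where $d\leq1$ and to $-H/\tilde\rho$ where $d\geq2$, with $|h|\leq C/\rho$ and $|\nabla h|\leq C/\rho^2$. We arrange that its higher derivatives on $\{d\leq4\}$ are bounded in terms of $w$. Let $X=X_w(s)$ minimize
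\[\Per(X)-\int_Xh.\]
By \eqref{eq:ball}, applied to $X$ and to its complement, $\{d\leq\frac12\}\subset X\subset\{d\leq3\}$. In dimension three, minimizers are smooth, and they converge smoothly with multiplicity one when the data converge smoothly. Hence $X$ is $K$-bounded for some $K=K(w)$.

It remains to bound the genus of a component $\Sigma$ of $\partial X$. No point $x\in\Sigma$ is $w$-thick. So comparing $X$ with $X\cup B$ gives
\[\area(\Sigma\cap B)\leq\area\partial B+\int_B|h|\leq Cw\rho(x)^2.\]
Thus, with $r_0=1/100$, every ball of radius $2r_0$ in $(\Sigma,\hat g)$ has area at most $Cw$.

The second variation and the Gauss equation give $\int_\Sigma(|\nabla\phi|^2+K_\Sigma\phi^2+C\rho^{-2}\phi^2)\geq0$ for all $\phi$, where $K_\Sigma$ is the Gauss curvature. Passing to $\hat g$ adds $\Delta_\Sigma\log\tilde\rho$ to the curvature form. Integrating this term by parts, we find that in $(\Sigma,\hat g)$
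\begin{equation}\label{eq:stable}
\int_\Sigma\bigl(2|\nabla\phi|^2+\hat K\phi^2+C\phi^2\bigr)\geq0.
\end{equation}

Suppose $\Sigma$ has genus at least two. A closed surface whose $r$-balls all have area at most $cr^2$ maps to a graph with fibers of diameter at most $r$ \cite{Guth}. So for small $w$, the surface $\Sigma$ has an open cover of multiplicity two by subsets of $r_0$-balls. If all these balls had abelian image in $\pi_1\Sigma$, then the simplicial volume of $\Sigma$ would vanish \cite{GromovVol}. So there is a point whose balls $B_r$ have nonabelian fundamental group, and hence $\chi(B_r)\leq-1$, for almost all $r\geq r_0$.

Let $L(r)$ be the length of $\partial B_r$. The Fiala--Hartman inequality states that $L'\leq2\pi\chi(B_r)-\int_{B_r}\hat K$ as distributions; see \cite{Castillon}. Take $\phi=f(r)$, where $f$ decreases smoothly from $1$ to $0$ on $[r_0,2r_0]$. Then
\[\int_\Sigma\hat K\phi^2=-\int(f^2)'\Bigl(\int_{B_r}\hat K\Bigr)dr\leq-2\pi-\int(f^2)''L\,dr\leq-2\pi+Cw.\]
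The other terms of \eqref{eq:stable} are at most $Cw$. For small $w$ this is a contradiction.
\end{proof}

\subsection{Linking numbers and slopes}\label{sec:link}

Fix a basis of $H_2(M;\mathbb Z)$. A degree-one map between copies of $M$ is an isomorphism on homology, and we use such maps to transport the basis. For a metric $g$, let $\LL(g)$ be the least number $\LL\geq1$ with the following two properties, where norms are $L^2$ norms:
\begin{itemize}
\item $|\int_M\omega\wedge d\omega|\leq\LL\|d\omega\|^2$ for every 1-form $\omega$;
\item $(\int_S\eta)^2\leq\LL\|\eta\|^2$ for every closed 2-form $\eta$ and every basis element $S$.
\end{itemize}
Note that $\LL(a^2g)\leq\max\{1,a\}\LL(g)$.

\begin{proposition}\label{prp:link}
For all $s$, we have $\LL(g(s))\leq2(1+6s)^{3/2}\LL(g(0))$.
\end{proposition}

\begin{proof}
The best constant in the first inequality is $\Lambda=1/|\lambda|$, where $\lambda$ is a nonzero eigenvalue of $*d$ of least modulus. It is attained at a 2-form $\eta=*\omega$ with $*d\omega=\lambda\omega$. The best constant $\Pi$ in the second is attained at a harmonic form $\eta=*\omega$, for which we put $\lambda=0$.

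In both cases Bochner's formula reads $\int(|\nabla\omega|^2+\Ric(\omega,\omega))=\lambda^2\|\eta\|^2$. Hold $\eta$ fixed and let the metric flow. Then
\begin{align*}
\frac d{ds}\|\eta\|^2&=\int\bigl(R|\omega|^2-2\Ric(\omega,\omega)\bigr)\\
&=\int\bigl(R|\omega|^2+2|\nabla\omega|^2\bigr)-2\lambda^2\|\eta\|^2
\geq-\Bigl(\frac9{1+6s}+2\lambda^2\Bigr)\|\eta\|^2.
\end{align*}
The left sides of the two defining inequalities do not involve the metric. Between surgeries $\Lambda$ and $\Pi$ are locally Lipschitz in $s$. Using $\eta$ as a test form at slightly earlier times gives, almost everywhere,
\[(\Lambda^2)'\leq\frac{18}{1+6s}\Lambda^2+4,\qquad\Pi'\leq\frac9{1+6s}\Pi.\]
These integrate to the stated bound, provided that surgery increases neither $\Lambda$ nor $\Pi$.

To check this, we define a degree-one Lipschitz map $\varphi$ from $M$ before the surgery to $M$ after it. In the notation of (R4), $\varphi$ is the identity on the part kept, and on each neck for $z\leq z_0$. It sends the rest of the neck radially into the cap at speed $b$ until it reaches the tip. It sends the ball beyond that level to the tip.

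Where $\varphi$ is not locally constant it is injective, and we claim that its singular values satisfy $\sigma_i\sigma_j\leq\sigma_k$ for distinct $i,j,k$. For $z\leq z_0$ they are equal and at most $1$, so the claim holds. For $z>z_0$ they are $(\psi,\psi,b)$ with $\psi\leq b<1$, up to factors that tend to $1$ with $\delta$. So the claim holds there for small $\delta$. It gives the pointwise inequality $|\varphi^*\eta|^2dV\leq\varphi^*(|\eta|^2dV)$, and hence $\|\varphi^*\eta\|\leq\|\eta\|$.

Pulling back preserves periods and $\int\omega\wedge d\omega$. Also $\varphi^*\eta$ is supported where the metrics converge smoothly at the surgery time. So neither constant jumps up.
\end{proof}

\begin{lemma}\label{lem:slopes}
Let $X$ be a bounded central domain in $(M,g)$, uniformly triangulated with $n$ tetrahedra. Let $N$ be the order of the torsion subgroup of $H_1(M)$. Then the slopes $\alpha_X$ have coordinates at most $Cn^2N\LL(g)$ in bases of edge loops of length $O(n)$.
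\end{lemma}

\begin{proof}
Let $T$ be a boundary torus with small side $W$ and slope $\alpha$. Choose edge loops $a,b$ of length $O(n)$ forming a basis of $H_1(T)$. Push them into $W$ and into $X$, to get loops $a^-,b^-$ and $a^+,b^+$. These have Poincar\'e dual 2-forms of norm at most $Cn$, supported in the corresponding collars of $T$.

Suppose $H_1(T)\to H_1(M;\mathbb Q)$ is nonzero. It factors through $H_1(W)=\mathbb Z$, so $\alpha$ generates its kernel. The intersection numbers of $a$ and $b$ with our basis of $H_2(M)$ are integers of size at most $Cn\LL^{1/2}$. This bounds $\alpha$.

Otherwise the linking form $\theta(u,v)=\operatorname{lk}(u^-,v^+)$ is defined on $H_1(T)$, with values in $\frac1N\mathbb Z$. It is nonzero, since $\theta(a,b)-\theta(b,a)=\pm1$. Also $\theta(\alpha,\cdot)=0$, since $\alpha^-$ bounds in $W$. Polarizing the first property of $\LL$ bounds the entries of $\theta$ by $Cn^2\LL$. This again bounds $\alpha$.
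\end{proof}

\subsection{Quiet times}\label{sec:quiet}

We use a variant of Hamilton's normalized volume:
\[\Phi(g)=\int_M\max\{6,-R\}^{3/2}\,dV,\qquad\Phi(s)=\Phi\bigl(g(s)/(4s+1)\bigr).\]
Call a time $s$ \emph{$\xi$-quiet} when $s\geq1/\xi$ and $\Phi(s/2)-\Phi(s)\leq\xi$.

\begin{lemma}\label{lem:quiet}
The function $\Phi(s)$ is nonincreasing. Given $w$, $A$ and $\epsilon$, there is $\xi$ with the following property. If $s\in I$ is $\xi$-quiet, then in $g(s)/(4s+1)$ the $A$-ball about each $w$-thick point is $\epsilon$-close, in $C^{\lceil1/\epsilon\rceil}$, to an $A$-ball in a complete hyperbolic 3-manifold.
\end{lemma}

\begin{proof}
We have $\Phi(s)=\int u^{3/2}\,dV_{g(s)}$, where $u=\max\{6/(4s+1),-R\}$. Both entries of this maximum satisfy $\partial_su\leq\Delta u-\frac23u^2$, so $u$ does weakly. Since $\partial_s\,dV=-R\,dV$,
\[\Phi'(s)\leq-\int u^{3/2}(u+R)\,dV\leq0.\]
By (R4), surgery does not increase $\Phi$.

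For the second claim we argue as in \cite[7.2]{Perelman}. Take counterexamples with $\xi\to0$, and rescale them so that $s=1/4$. By (R1), a subsequence converges on a backward parabolic neighborhood of the thick point. In the limit $u=3/(2s)$ and $u+R=0$. The evolution equation for $R$ then forces the traceless Ricci tensor to vanish, so the final slice has curvature $-1$. In particular $R<0$ there. By (R2), we may repeat the argument around each point reached, on a ball whose radius depends only on a bound for the distance to the base point. So the limit extends to a complete hyperbolic manifold, a contradiction.
\end{proof}

A \emph{cusp segment} is a product $T\times[r_1,r_2]$ with metric $dr^2+e^{-2r}g_T$, where $g_T$ is a flat metric on the torus $T$. We call $r$ the \emph{depth}.

\begin{proposition}\label{prp:quiet}
Given $K$ and $\epsilon$, there are $\xi$, $c$ and $C$ with the following property. Let $s\in I$ be $\xi$-quiet, let $g=g(s)/(4s+1)$, and let $X$ be a $K$-bounded central domain in $(M,g)$. Then the $c$-neighborhood of $X$ lies in a $C$-bounded central domain $Y$ for which one of the following holds.
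\begin{enumerate}
\item[(long)] A neighborhood of $Y$ has a $C$-bounded metric, 2-bi-Lipschitz to $g$, with sectional curvatures within $\epsilon$ of $-1$. In it, each component of $\partial Y$ is the level $r=2$ of a cusp segment $T\times[1,3]$ that deepens away from $Y$. Its slope has length greater than $7$ at depth $3$.
\item[(short)] A neighborhood of $Y$ embeds isometrically in a copy $(M,g')$ of $M$, in which $Y$ is central with the same slopes. Moreover
\[R_{g'}\geq-9,\qquad\Phi(g')\leq\Phi(g)-c,\qquad\LL(g')\leq C\LL(g).\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\mu$, much smaller than the Margulis constant, such that $\inj>2\mu$ near $X$. Fix a large universal depth $r_0$. Then choose $\ell_0$ small, and finally apply Lemma \ref{lem:quiet} with large radius and high accuracy.

Let $Y'$ be the component of $\{\inj\geq\mu\}$ containing $X$. A point with $\inj\geq\mu$ near the center of an almost hyperbolic ball is $w$-thick, for a $w$ depending only on $\mu$. So by connectedness, Lemma \ref{lem:quiet} supplies a hyperbolic model at every point of $Y'$. A frontier point of $Y'$ lies close to the boundary of a Margulis tube or cusp of its model. A tube whose core has length at least $\ell_0$ has diameter bounded in terms of $\ell_0$. So it corresponds to a solid torus in $M$, which we add to $Y'$.

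As $\ell_0\to0$, the models at the remaining frontier points approach cusps of rank one or two, down to depth $r_0+2$. Normalize their Busemann functions to vanish where $\inj=\mu$. They then nearly agree on overlaps, and a partition of unity patches them into a smooth function $r$. Each component $T$ of $\{r=0\}$ is a closed orientable surface, locally close to a flat torus or flat cylinder of fixed systole. So $T$ is a torus, though possibly a long one.

Let $g_T$ be the conformal flat metric on $T$ with that same systole. It is smoothly close to the induced metric. Indeed, in a limit we would get a conformal map between flat tori or cylinders of equal systole, and such a map is an isometry. Flowing along $\nabla r$ now gives disjoint collars on which $g$ is as close as we like to a cusp segment $T\times[0,r_0+1]$.

Let $Y$ consist of $Y'$, the added solid tori, and these collars down to depth $2$. It is bounded, and it is central by Lemma \ref{lem:central}. If every slope has length greater than $7$ at depth $3$, then interpolating to the exact cusp metrics gives case (long).

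Otherwise choose a torus $T$ whose slope $\alpha$ has length at most $7$ at depth $3$. Let $a\geq c$ be the area of its cross-section at depth $r_0$. Make the metric exactly that of the cusp near depth $r_0$. This changes $\Phi$ by an arbitrarily small multiple of $a$. Now discard everything beyond depth $r_0$. The discarded part contains a collar of volume at least $0.4a$, so $\Phi$ drops by at least $5a$.

We close up with a solid torus $V$ carrying a metric $dr^2+f(r)^2dx^2+k(r)^2dy^2$. Here $x,y$ are orthonormal flat coordinates on $T$, with $x$ along $\alpha$. Put $P=-f'/f$ and $Q=-k'/k$, so that
\[R=2(P+Q)'-2(P+Q)^2+2PQ.\]
On a short interval, move $(P,Q)$ from $(1,1)$ to $(2,0)$ keeping $P+Q=2$. Then keep $k$ constant, and close off the $(r,x)$-surface with a cap of Gauss curvature at least $-4$. Because $\alpha$ has length at most $7e^{3-r_0}$ here, the cap can be as shallow as we like when $r_0$ is large. So we may arrange that $R\geq-8$ on $V$ and $\vol V\leq a/100$. The geometry of $V$ is bounded in terms of $\mu$. The new manifold is $M$, by Lemma \ref{lem:central}. Its metric $g'$ has $R\geq-9$ and $\Phi(g')\leq\Phi(g)-a$.

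Finally, define a degree-one map $\varphi:(M,g)\to(M,g')$. It is the identity down to depth $r_0$. It maps $T\times[r_0,r_0+1]$ onto $V$, collapsing the deepest torus onto the core along $\alpha$. It maps the rest of the small side into the core, which is possible because $\alpha$ is the null-homologous slope there.

Suppose $\LL(g')>1$, and let $\eta$ be an extremal form. It is harmonic or an eigenform with $|\lambda|<1$. So interior elliptic estimates bound $|\eta|$ at each point of $V$ by its $L^2$ norm on a ball of definite size. Also $\varphi^*\eta=0$ wherever $\varphi$ maps into the core. Summing over a cover of $V$ with bounded overlap gives $\|\varphi^*\eta\|\leq C\|\eta\|$. Hence $\LL(g')\leq C\LL(g)$.
\end{proof}

\section{Certificates}

\subsection{Three-sphere certificates for fillings}

Let $(X,\alpha)$ be a presentation of bit-size $n$, with at most one torus unfilled. Cone off the boundary spheres. Give each boundary torus a one-vertex triangulation by layering and folding, as in \cite[\S3.3]{HH}, keeping track of the slopes. If a slope is that of an edge, glue in a triangulated solid torus of bounded size. All this takes polynomial time.

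A normal curve system on a one-vertex torus is determined by its three arc counts in one triangle. The trivial curve has counts $(1,1,1)$, and every essential curve has a zero count \cite{JS}. A surface \emph{crosses} a torus when it meets it in an essential curve.

\begin{definition}
Let $F$ be a connected normal or octagonal surface in $X$. Form $\hat F$ by capping each boundary curve that is trivial or has the filling slope. Call $F$ \emph{positive} when $\chi(\hat F)>0$.

A list of disjoint such surfaces is \emph{admissible} when it passes the following test, read in order. Each $\hat F_i$ must be a sphere or a disc. If it is a disc, we replace the slope of the torus containing $\partial\hat F_i$ by the slope of $\partial\hat F_i$ before continuing.
\end{definition}

With the final slopes, all members of the list cap to spheres. When we change the slope of a filled torus, that torus is compressible from outside. So the change replaces a connected summand of Heegaard genus at most one by $S^1\times S^2$, and leaves the rest of the manifold alone.

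\begin{lemma}\label{lem:greedy}
Suppose $X(\alpha)$ contains no projective plane. Then there is an admissible list $\FF$ of $O(n)$ normal surfaces, of total weight $2^{O(n^3)}$, such that the following hold for the final slopes.
\begin{enumerate}
\item[(a)] Every positive normal surface disjoint from $\FF$ is normally parallel to a member.
\item[(b)] If a component of $X\setminus\FF$ contains a positive octagonal surface, then it contains one of weight $2^{O(n^3)}$.
\item[(c)] A boundary torus not crossed by $\FF$ is incompressible in the manifold obtained by performing the other fillings.
\end{enumerate}
\end{lemma}

\begin{proof}
We build $\FF$ greedily from pairwise non-parallel surfaces. Changes of slope create no projective planes, so positive surfaces cap to spheres or discs. Every member is adjacent to an exceptional cell. Otherwise it would be parallel to another member, or bound a twisted $I$-bundle whose core caps to a projective plane. So there are never more than $O(n)$ members, and the $I$-bundle has $O(n)$ components.

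Suppose $F$ is positive, disjoint from the current list, and not parallel to a member. We describe surfaces in its component of $X\setminus\FF$ by $O(n)$ variables. There is one for each disc type used by $F$ in an exceptional cell, and one for the number of sheets in each component of the $I$-bundle. The matching equations have bounded coefficients.

On a torus crossed by $\FF$, all boundary curves are automatically capped. On any other torus, the essential curves run through the central regions of the two triangles, and we constrain the three arc counts in one such region. If $F$ crosses the torus in the filling slope, we require these counts to be a nonnegative integer combination of that slope and $(1,1,1)$. Otherwise we require that the count which is smallest for $F$ be smallest. The resulting system has $O(n)$ variables and coefficients $2^{O(n)}$, \emph{whatever the weight of $\FF$}.

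For a solution, let $\chi^*$ be its Euler characteristic plus the number of boundary curves that are trivial, lie on a crossed torus, or are constrained to have the filling slope. This function is linear. It is at most the Euler characteristic after capping, with equality for $F$.

Write $F$ as a sum of fundamental solutions. Some summand $G$ has $\chi^*>0$, and so is positive. It is not parallel to a member of $\FF$, because such a summand could be made disjoint from the others, while $F$ is connected. Its variables are $2^{O(n^2)}$, by the standard bound on fundamental solutions, as in \cite{HLP}. Hence
\[\wt(G)\leq2^{O(n^2)}(\wt(\FF)+1).\]
If $F$ is normal then so is $G$, and we add $G$ to the list. After $O(n)$ steps we reach (a). If $F$ is then octagonal, $G$ cannot be normal, which gives (b).

For (c), suppose an uncrossed torus has a compressing disc $E$. Surger $E$ off the capped members, which are spheres. Arrange that it meets the filling solid tori in meridian discs. Among all such compressing discs, minimize first the number of meridian discs and then the weight of $E\cap X$.

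The usual normalization moves do not cross $\FF$. A boundary compression joining two meridian curves would remove two meridian discs. Every other move leaves a compressing disc with no more meridian discs, and either lowers the weight or simplifies the intersection with the faces and tetrahedra. So we may take $E\cap X$ normal. It is positive and crosses the torus, contrary to (a).
\end{proof}

\begin{corollary}\label{cor:disc}
Suppose $X(\alpha)$ contains no projective plane, and its boundary is one compressible torus. Then the compressing slope has polynomial bit-size, and there is a short certificate that it bounds a disc.
\end{corollary}

\begin{proof}
Changes of the other slopes affect neither compressibility nor the compressing slope. So by (c), the list $\FF$ crosses the torus. The certificate is the list up to the first member that does so, which caps to a disc. Admissibility is checked by \cite{AHT}, from the coordinates of the union and of the members.
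\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filled}]
Suppose $X(\alpha)\cong S^3$. We first find an admissible list of weight $2^{O(n^3)}$ that crosses \emph{every} boundary torus.

Start with the list $\FF$ of Lemma \ref{lem:greedy}. Let $Z$ be the filling along the final slopes. It is a connected sum of copies of $S^1\times S^2$. Extend the triangulation of $X$ over $Z$ so that meridians and trivial curves bound normal discs, for instance by layered solid tori. This triangulation may be huge, but it is not part of the certificate.

Let $T$ be a boundary torus not crossed by $\FF$. Let $P\subset T$ be the punctured torus outside the trivial curves of $\FF$, and let $U$ be the component of $X\setminus\FF$ containing $P$. We make two observations.

\emph{First, a sphere in $Z$ can cross $T$ only in the filling slope.} Otherwise an innermost disc argument would compress $T$ away from its solid torus, contrary to (c). This applies to every uncrossed torus. So if $S$ is a normal or octagonal sphere in $Z$ disjoint from the capped members, then every component of $S\cap X$ is positive. If $S$ is normal, these components are parallel to members by (a), and $S$ does not cross $T$.

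\emph{Second, if $S$ is an almost normal sphere and $N(S)$ contains $P$ up to a collar of $\partial P$, then $S$ crosses $T$.} Suppose not. The description of $N(S)$ along edges shows that $S$ meets $T$. Let $\gamma$ be its trivial curve farthest from the vertex. It cuts off a middle segment from each of the three edges of $T$. These segments lie in $N(S)$, so the normalization pushes across them. The curve $\gamma$ is unchanged until the first such push, which turns it into two curves parallel to an edge. No edge has the filling slope, so this contradicts the first observation.

Extend the capped members to a maximal family of normal spheres in $Z$. None of these crosses $T$. So $P$, less a collar, lies in one complementary piece. Let $S$ be the almost normal sphere given by Theorem \ref{thm:RT} in that piece. By maximality, $N(S)$ is the whole piece up to collars. Hence $S$ crosses $T$. A pair of boundary spheres tubed inside a tetrahedron does not cross $T$, so $S$ is octagonal. A component of $S\cap X$ that crosses $T$ is positive and lies in $U$. By (a), it is octagonal.

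By (b), $U$ contains a positive octagonal surface $G$ of weight $2^{O(n^3)}$. By (c), $\hat G$ is a sphere rather than a disc. The boundary of $N(\hat G)$ is normal, so it meets $U$ in surfaces parallel to members. These cut off collars from $U$, and an octagon cannot lie in such a collar. So $N(\hat G)$ contains $U$ up to collars. By the second observation, $G$ crosses every uncrossed torus whose punctured torus lies in $U$. Appending one such $G$ for each relevant $U$ gives the desired list.

Next we triangulate the closed manifolds obtained by cutting $Z$ along the capped list and filling in balls. Cut $X$ along the list, obtaining the exceptional cells and an $I$-bundle. The base of this bundle is planar, since the members are planar and $Z$ contains no projective plane. The verifier checks that the bundle is untwisted.

The bundle may have exponentially many vertical boundary annuli lying wholly in $\partial X$. But each lies between two capped curves, so it is filled in $Z$ by a copy of $D^2\times I$. This merely caps a boundary circle of the planar base. We may therefore ignore these annuli. Orbit counting determines the other vertical annuli and their incidences with the exceptional cells, as in \cite[Thm.~9.3]{Lackenby}. This yields, in polynomial time, a triangulation of the cut manifold with those annuli filled. On it are marked the $O(n)$ remaining boundary curves of the copies of the members.

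Attach 2-handles along the marked curves. Every torus was crossed, so the capping discs cut every filling solid torus into balls. Hence the boundary now consists of spheres, and coning them off gives the required closed manifolds. Each of them is $S^3$.

The certificate is the list, together with a certificate from Theorem \ref{thm:known}(a) for each of these triangulations. The verifier checks that the list is admissible and crosses every torus, builds the triangulations, and checks their certificates. It then knows that $Z$ is a connected sum of copies of $S^1\times S^2$. So $X(\alpha)$ is a connected sum of manifolds of Heegaard genus at most one. Last, it checks that $H_1(X(\alpha))=0$, which forces $X(\alpha)\cong S^3$.
\end{proof}

\subsection{Changing presentations}

Call two presentations of closed manifolds \emph{linked} when there is a short certificate that these manifolds have isomorphic fundamental groups. The time is measured against the sizes of both presentations.

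\begin{lemma}\label{lem:retriangulate}
Let $X$ be a domain that is bounded in each of two uniformly bi-Lipschitz metrics. Then its two uniform triangulations, with the same slopes, are linked.
\end{lemma}

\begin{proof}
Approximate the identity of $X$ by cellular maps between the two triangulations, preserving the boundary. By bounded geometry, we can send edges to paths of bounded length and triangles to discs of bounded area. Both composites are homotopic to the identity on the 1-skeleton by homotopies of bounded size on each edge. These paths and discs, listed explicitly, certify an isomorphism of fundamental groups. They also determine its effect on the boundary tori. The verifier checks by integer arithmetic that the slopes correspond.
\end{proof}

\begin{lemma}\label{lem:side}
Suppose $X(\alpha)$ is simple. Let $W$ be the small side of a simplicial sphere or torus in the interior of $X$. In the torus case, let $\beta$ be the slope that is null-homologous in $W$. There is a short certificate of the following two facts: $\pi_1W$ has cyclic image in $\pi_1X(\alpha)$; and replacing $W$ by a ball, or by a solid torus with meridian $\beta$, does not change the manifold.
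\end{lemma}

\begin{proof}
Both sides have presentations given by subcomplexes of $X$. For a sphere, apply Theorem \ref{thm:filled} to $W$ capped with a ball.

For a torus, the certificate has three parts: a slope $\mu$ meeting $\beta$ once; a certificate that $W(\mu)\cong S^3$; and a certificate that $\beta$ bounds a disc in $W$ or that $\mu$ bounds a disc outside $W$. These exist by Theorem \ref{thm:filled} and Corollary \ref{cor:disc}.

If $\beta$ bounds a disc in $W$, then $W$ is the connected sum of a solid torus with $W(\mu)$. So it is a solid torus with meridian $\beta$. If $\mu$ bounds a disc outside, then $W$ and a neighborhood of that disc form a ball. The same holds after the replacement. Either way, both facts follow.
\end{proof}

\begin{corollary}\label{cor:nested}
Let $X$ be a triangulated central domain in a simple manifold, and let $X'$ be a central subcomplex in its interior. Then $(X,\alpha_X)$ and $(X',\alpha_{X'})$ are linked.
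\end{corollary}

\begin{proof}
By Lemma \ref{lem:central}(b), we may apply Lemma \ref{lem:side} to the complementary components of $X'$ in $X(\alpha_X)$, one after another.
\end{proof}

\subsection{Negative curvature certificates}

We use the following smoothing lemma, proved in the appendix.

\begin{lemma}\label{lem:smooth}
For each $L$ there is $\epsilon_0>0$ with the following property. Let $\ell\leq1$. Consider a simplicial 3-manifold of vertex degree at most $L$, built from hyperbolic tetrahedra with edge lengths in $[\ell/L,L\ell]$ and volumes at least $\ell^3/L$. Suppose each interior edge has cone angle within $\epsilon_0\ell^2$ of $2\pi$, with equality to $2\pi$ if the edge meets the boundary. Then the metric can be changed near the singular edges to a smooth metric of negative curvature.
\end{lemma}

\begin{proposition}\label{prp:negative}
There is a universal $\epsilon>0$ such that, in case (long) of Proposition \ref{prp:quiet}, a uniform triangulation of $Y$ has a short certificate that $Y(\alpha_Y)$ is hyperbolic.
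\end{proposition}

\begin{proof}
Fix $L$ larger than the universal bounds for uniform triangulations. The certificate gives $\ell$, and the hyperbolic cosine of a length for each edge, as rational numbers. For each boundary torus, it also gives a rational lattice $\Gamma$ of translations of the upper half-space. Finally, it gives rational coordinates for the tetrahedra meeting that torus.

The verifier checks the hypotheses of Lemma \ref{lem:smooth}. It checks that the coordinates embed each boundary layer isometrically in $\Hth/\Gamma$, with the torus parallel to the cusp cross-sections and facing the cusp. It checks that the slope has length greater than $2\pi$ on a cross-section beyond the layer. These are homology computations and numerical tests on single edges, or on pairs of tetrahedra and their nearby translates. They take polynomial time.

If the checks succeed, attach the cusp ends to $Y$ and apply Lemma \ref{lem:smooth}. The result is negatively curved, with exactly hyperbolic cusps on which the slopes are longer than $2\pi$. The Gromov--Thurston $2\pi$ theorem \cite{BH} replaces such cusps by negatively curved solid tori. So $Y(\alpha_Y)$ is hyperbolic.

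To construct the certificate, triangulate a neighborhood of $Y$ with small mesh $\ell$, in the metric of case (long). Replace each simplex by the hyperbolic one with the same edge lengths. By Rauch comparison, normal coordinates identify each star with a region of $\Hth$ with distortion $1+O(\epsilon\ell^2)$. The images of the vertices around an edge span tetrahedra in $\Hth$ with angle sum $2\pi$. The simplices have universal shape bounds, so our cone angles are $2\pi+O(\epsilon\ell^2)$, with a universal constant. This fixes $\epsilon$. In the cusp segments the structure is exact.

Now subdivide at midpoints to cut out $Y$. Perturb the lattices, the coordinates and the remaining edge data to nearby rationals. All the inequalities hold with room to spare, so polynomially many digits suffice.
\end{proof}

\subsection{Collapse certificates}

\begin{proposition}\label{prp:collapse}
There is a universal $w_0>0$ with the following property. Let $D\subset X$ be bounded central domains in $(M,g(s)/s)$. Suppose that no point of a definite neighborhood of $D$ is $w_0$-thick. Suppose also that $X$ contains a definite neighborhood of $B(x,\rho(x)/4)$ for each $x\in D$. Then a sufficiently fine uniform triangulation of $X$ has a short certificate that $X(\alpha_X)$ is not hyperbolic.
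\end{proposition}

\begin{proof}
The certificate is a cover of $X(\alpha_X)$ by connected sets with virtually nilpotent image in the fundamental group. The closures $W_j$ of the complementary components of $D$ are among these sets, and are certified by Lemma \ref{lem:side}.

The other sets come from the generalized Margulis lemma \cite[Thm.~1]{KW}. It gives a small universal $\kappa$ such that $\pi_1B(x,10\kappa\rho(x))$ has virtually nilpotent image in $\pi_1B(x,\rho(x)/4)$. Choose a maximal family of disjoint balls $B(x_i,\kappa\rho_i)$, with $x_i\in D$ and $\rho_i=\rho(x_i)$. Choose connected subcomplexes $U_i\subset U_i^+$ such that
\[B(x_i,5\kappa\rho_i)\subset U_i\subset B(x_i,10\kappa\rho_i),\qquad B(x_i,\rho_i/4)\subset U_i^+.\]
Since $D$ is bounded, $\rho_i\geq c$. So this is possible at a constant mesh, with a bounded number of simplices in each $U_i^+$. There are finitely many pairs of complexes of that size. The verifier holds the fixed list of those pairs for which $\pi_1U$ has virtually nilpotent image in $\pi_1U^+$.

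Let $\NN$ be the complex with one $k$-simplex for each \emph{component} of each $(k+1)$-fold intersection of sets of the cover. Label the barycenter of each simplex of $X$ by a set containing that simplex. This defines the canonical map $f:X(\alpha_X)\to\NN$, which is constant on each filling solid torus or ball. The verifier computes $f_*[X(\alpha_X)]\in H_3(\NN;\mathbb Q)$ by linear algebra, and accepts if it is zero.

Suppose $X(\alpha_X)$ is hyperbolic. Each component of the preimage in $\Hth$ of a set of the cover has trivial or cyclic stabilizer. Assign to it, equivariantly, a point of $\Hth\cup\partial\Hth$ fixed by that stabilizer. A 3-simplex of $\NN$ then determines four points, up to a deck transformation. The signed volume of their straight simplex is a 3-cocycle on $\NN$. Its value on $f_*[X(\alpha_X)]$ is the volume of the manifold, which is nonzero. So the verifier never accepts a hyperbolic manifold.

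It remains to show that the class vanishes for our cover. We may compute it in $M$, using any subordinate partition of unity. Take cutoff functions equal to $1$ on $B(x_i,4\kappa\rho_i)$ and supported in $B(x_i,5\kappa\rho_i)$. On $W_j$ take $\min\{1,\operatorname{dist}(\cdot,D)/\kappa\rho\}$. These functions sum to at least $1$, and by volume comparison the cover has universally bounded multiplicity. So the resulting map $f$ has $|df|\leq C/\rho$. The part of $f(M)$ in the open star of $U_i$ therefore has 3-dimensional mass at most
\[C\rho_i^{-3}\vol U_i\leq Cw_0.\]

Push $f$ into the 3-skeleton by the radial projections of Federer and Fleming. This takes a bounded number of rounds, and each multiplies the mass in such a star by at most a universal constant. The $W_j$ are disjoint, so every 3-simplex has a vertex $U_i$. Hence the degree over each 3-simplex is an integer of size at most $Cw_0$. For small $w_0$ it is zero.
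\end{proof}

\subsection{Simple manifolds}

The next lemma starts the flow. Its proof is in the appendix.

\begin{lemma}\label{lem:start}
Let $\TT$ be a triangulation of a simple manifold $M$ with $t$ tetrahedra. There are a metric $g_0$ on $M$ and a bounded central domain $Y_0$ such that $R\geq-9$, the numbers $\Phi(g_0)$ and $\log\LL(g_0)$ are polynomially bounded in $t$, and a uniform triangulation of $Y_0$ is linked to $\TT$.
\end{lemma}

\begin{theorem}\label{thm:simple}
A triangulated simple manifold has a short certificate that it is hyperbolic, or a short certificate that it is not. The verification does not assume that the manifold is simple.
\end{theorem}

\begin{proof}
We first fix the constants. Choose $w_0$ small enough for Propositions \ref{prp:cut} and \ref{prp:collapse}, and write $X^0(s)=X_{w_0}(s)$. By (R3) and Shi's estimates, there is $\theta>1$ such that $X^0(s)$ survives to time $\theta s$. It is still bounded there, and its metric has changed by a bounded factor. Choose a small $w_1$ such that its points are $w_1$-thick at both times, and write $X^1(s)=X_{w_1}(s)$. Choose $w_2$ so that $B(x,\rho(x)/4)$ is $w_2$-thick for all $x\in X^1(s)$.

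Take $\epsilon$ from Proposition \ref{prp:negative}. Take $\xi$ from Proposition \ref{prp:quiet}, applied with this $\epsilon$ and the bounds for $X^0$. That proposition and Lemma \ref{lem:start} produce domains $Y$ with fixed bounds. By (R3), there is a constant $\tau>0$ such that, in a new flow starting from their metrics, they survive to time $\tau$ with bounded distortion and are $w_1$-thick there.

The construction runs in rounds. A round begins with a metric on $M$ with $R\geq-9$, and a bounded central domain, which we call the \emph{current} domain. The first round begins with $g_0$ and $Y_0$. Start a flow, and at each time $s=\tau,\tau\theta,\tau\theta^2,\ldots$ do the following.
\begin{enumerate}
\item Retriangulate the current domain uniformly in $g(s)/s$. Enlarge it to the component $X$ of $X^1(s)$ that contains it. This is central by Lemma \ref{lem:central}.
\item Cut $X$ along $\partial X^0(s)$, and let $D$ be the central piece.
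\item If $D$ is not a component of $X^0(s)$, then it keeps a definite distance from the $w_0$-thick points. Enlarge $X$ to a component of $X_{w_2}(s)$, and finish with Proposition \ref{prp:collapse}.
\item Otherwise make $D$ the current domain. If $s$ is not $\xi$-quiet, go on to the next time.
\item If $s$ is $\xi$-quiet, enlarge $D$ to the domain $Y$ of Proposition \ref{prp:quiet}. In case (long), finish with Proposition \ref{prp:negative}. In case (short), begin a new round with $g'$ and $Y$.
\end{enumerate}

Surgeries between two consecutive times alter the small sides of the current domain only inside balls. So they preserve its centrality and its slopes. Thus every change of presentation above is a retriangulation or a passage between nested central domains. By Lemma \ref{lem:retriangulate} and Corollary \ref{cor:nested}, consecutive presentations are linked.

Now we count. Put $V=1+\Phi(g_0)$. The quantity $\Phi$ never increases, and it drops by a constant between rounds. So there are $O(V)$ rounds. In each round, one of the first $O(V)$ times is quiet. So we may take $I=[\tau,e^{CV}]$, and there are $O(V^2)$ presentations in all. Since $\vol(M,g(s)/s)\leq CV$ for $s\geq\tau$, each has $O(V)$ tetrahedra.

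By Propositions \ref{prp:link} and \ref{prp:quiet}, each round multiplies $\LL$ by at most $e^{CV}$. So every metric used has
\[\log\LL\leq\log\LL(g_0)+CV^2.\]
The torsion subgroup of $H_1(M)$ has order $2^{O(t)}$. By Lemma \ref{lem:slopes}, every slope has polynomial bit-size.

The certificate consists of the presentations, the certificates linking them, and the final certificate. The links prove that the last manifold has the same fundamental group as the input. So one is hyperbolic exactly when the other is. None of the verifications assumes anything about the input.
\end{proof}

\subsection{Hyperbolicity}

We can now prove the remaining results of the introduction.

\begin{proof}[Proof of Corollary \ref{cor:s3}]
Let $M\not\cong S^3$ be closed. We may assume $H_1(M)=0$, so that $M$ contains no projective plane. Lemma \ref{lem:greedy} gives a maximal family of normal spheres. Cutting along it, as in the proof of Theorem \ref{thm:filled}, triangulates irreducible summands of $M$ in polynomial time. One of them is not $S^3$. It is hyperbolic, toroidal, or Seifert fibered with nonabelian fundamental group. Accordingly Theorem \ref{thm:simple}, Theorem \ref{thm:known}(c) or Theorem \ref{thm:known}(e) certifies that it is not simply connected.
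\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If some boundary component of $M$ is not a torus, then $M$ is not hyperbolic and no certificate is needed.

Suppose $M$ is closed. If it is simple, and in particular if it is hyperbolic, use Theorem \ref{thm:simple}. If it is elliptic, or irreducible and toroidal, use Theorem \ref{thm:known}. If it is reducible, then it contains a fundamental projective plane or a fundamental essential sphere \cite[\S2]{HH}. A projective plane or a nonseparating sphere is itself a certificate of non-hyperbolicity. For a separating sphere, we add certificates from Corollary \ref{cor:s3} for the two summands.

Suppose $M$ is cusped. Membership in \coNP{} follows from \cite[Thm.~1]{HH} and Corollary \ref{cor:s3}. For membership in \NP{}, we first certify that $M$ is irreducible, by Theorem \ref{thm:known}(b). We then reduce to the closed case by a majority vote.

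Let $M$ have $b$ boundary tori, each with a one-vertex triangulation. Let $\sigma_k$ be the ratio of the Fibonacci numbers with indices $mk+1$ and $mk$, where $m$ is a large constant. Distinct slopes $\sigma_k$ then have large intersection number, and distance at least three in the Farey graph. For $1\leq k\leq2b+1$, let $M_k$ be the result of filling every torus along $\sigma_k$. Layered solid tori triangulate $M_k$ in polynomial time. We claim that $M$ is hyperbolic exactly when at least $b+1$ of the $M_k$ are.

If $M$ is Seifert fibered, then no $M_k$ is hyperbolic. Otherwise consider its JSJ decomposition. In each hyperbolic piece, choose disjoint cusp neighborhoods with cross-sections of area at least a universal constant. Call a slope on $\partial M$ \emph{bad} if it has length at most $2\pi$ in a hyperbolic piece, or meets the fiber at most once in a Seifert piece. By the choice of $m$, each torus has at most one bad $\sigma_k$. So at least $b+1$ of the fillings use no bad slope.

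If $M$ is hyperbolic, these fillings are hyperbolic by the $2\pi$ theorem. If not, then $M$ has a JSJ torus. In these fillings, each hyperbolic piece stays negatively curved, and each Seifert piece gains a singular fiber for each filled torus. So every piece stays irreducible with incompressible boundary, and the fillings are toroidal. This proves the claim.

The certificate consists of the certificate of irreducibility and certificates from Theorem \ref{thm:simple} for $b+1$ hyperbolic fillings.
\end{proof}

\section{Discussion}

A link diagram yields a triangulation of the exterior in polynomial time \cite{HLP}. So Theorem \ref{thm:main} also places hyperbolicity of links in $S^3$ in $\NP\cap\coNP$. It shows as well that {\sc hyperbolicity} is neither \NP-hard nor \coNP-hard unless $\NP=\coNP$.

Our constants come from compactness arguments, and we have not computed them. The same goes for the finite list in Proposition \ref{prp:collapse}. So the certificates are of no practical use as they stand. Haraway and Hoffman \cite[\S4]{HH} ask whether polynomially many Pachner moves always lead to a triangulation with a strict angle structure. That would give a far simpler certificate in the cusped case, and our argument does not decide it.

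For a closed hyperbolic input, our sequence ends at an almost hyperbolic metric. Two triangulations of one manifold may lead to different such metrics, and we have not shown how to compare them.

\begin{question}
Does the homeomorphism problem for hyperbolic 3-manifolds lie in \NP{}?
\end{question}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
Rescale so that the edges have length comparable to $1$. The curvature is now $-\ell^2$. Put $e=\epsilon_0\ell^2$. Implied constants depend only on $L$.

Near an edge with cone angle $2\pi q$, the metric is the smooth metric of constant curvature, in cylindrical coordinates, with its angular term multiplied by $q^2$. Replace $q^2$ by $1+(q^2-1)\psi$. Here $\psi$ is a cutoff that vanishes near the edge and equals $1$ outside a thin spindle around it. Near each endpoint we take $\psi$ to depend only on the angle to the edge. The shape bounds let us choose the spindles disjoint and of definite size.

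The new metric is smooth away from the vertices. Outside balls of definite radius about them, its curvature is $-\ell^2+O(e)$. In such a ball it has the form $dr^2+\ell^{-2}\sinh^2(\ell r)\,g_1$, where $g_1$ is a smooth metric on $S^2$ whose curvature is $1+O(e)$ in $C^3$. By uniformization, $g_1$ is within $O(e)$ of a round metric in $C^2$. Interpolate radially to that round metric near the center. The curvature is then $-\ell^2+O(\epsilon_0\ell^2)$ everywhere, which is negative for small $\epsilon_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:start}]
Subdivide $\TT$ so that it is simplicial. Let $Y_0$ be the union of the 0-, 1- and 2-handles of the dual handle structure. Its complement consists of balls, so it is central. Give the 0- and 1-handles fixed metrics. Give the 2-handle dual to an edge of degree $d$ the metric $\Delta_d\times[0,1]$, where $\Delta_d$ is a hemisphere of perimeter proportional to $d$, smoothed to have a product collar. Round the corners in a fixed way.

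Each boundary sphere is then assembled from standard pieces and discs $\Delta_d$, in the pattern of a vertex link. A triangulated 2-sphere with $m$ triangles reduces to the boundary of a tetrahedron by $O(m^2)$ Pachner moves. Each move alters boundedly many standard pieces, and changes boundedly many degrees by one. So the metrics before and after it are related by a diffeomorphism that, with its inverse, has uniformly bounded derivatives. Interpolate across one copy of $S^2\times[0,1]$ for each move, and finish with a fixed ball.

This gives a metric $g_0$ on $M$ with bounded geometry and polynomial volume. Scaling by a constant achieves $R\geq-9$, and then $\Phi(g_0)$ is polynomial. Retracting $Y_0$ to the dual 2-skeleton gives paths and discs of polynomial size. As in Lemma \ref{lem:retriangulate}, they link $Y_0$ to $\TT$.

Finally, cover $M$ by the open stars of a uniform triangulation. The \v Cech--de Rham construction, with the $L^2$ Poincar\'e lemma on the stars, turns a closed 2-form $\eta$ into a simplicial cocycle of norm at most $C\|\eta\|$. It turns a primitive $a$ of that cocycle into a primitive of $\eta$ of norm at most $C(\|a\|+\|\eta\|)$. The coboundary matrices have polynomial size and entries $0,\pm1$. So Cramer's rule gives primitives whose norm is larger by a factor at most exponential in a polynomial in $t$. Likewise $H_2(M;\mathbb Z)$ has a basis of cycles with coefficients of polynomial bit-size. With this basis, $\log\LL(g_0)$ is polynomially bounded.
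\end{proof}

\end{document}
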